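\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\XX}{\mathbb X}
\newcommand{\YY}{\mathbb Y}
\newcommand{\bT}{\mathbf T}
\newcommand{\bI}{\mathbf I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fp}{\mathfrak p}
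\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ma}{\mathsf a}
\newcommand{\mb}{\mathsf b}
\newcommand{\mc}{\mathsf c}
\newcommand{\md}{\mathsf d}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Derived Hecke algebras for dihedral and exotic forms]{The derived Hecke algebra for real dihedral, tetrahedral and octahedral weight one forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

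\begin{abstract}
A conjecture of Harris and Venkatesh expresses the action of the derived Hecke operators on a weight one newform through the reductions of one global unit. We prove it for every form induced from a real quadratic field, with no hypothesis on ramification. We also prove it, up to a sign depending only on the coefficient prime, for all tetrahedral forms and for the octahedral forms whose cubic resolvent is totally real. In these exotic cases the unit comes from closed geodesics on a Shimura curve over a cubic field. It is carried to the modular curve by a homomorphism of Jacobians that respects the Shimura classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hecke eigenvalues of a weight one newform occur in both $H^0$ and $H^1$ of the Hodge bundle $\omega$ on a modular curve. Modulo $p^t$, each prime $N\equiv1\pmod{p^t}$ supplies a derived Hecke operator from the first group to the second. Harris and Venkatesh \cite{HV} predicted that these operators, for all $N$ and $p$ at once, are computed by the discrete logarithms of a single algebraic unit. This article settles the remaining dihedral cases of their conjecture, and proves it up to sign for two families of exotic forms.

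\subsection{The Shimura class}
Let $N,p\ge5$ be primes with $p^t\,\|\,N-1$ and $t\geq1$, and fix a surjection $\log:(\Z/N\Z)^\times\to\Z/p^t\Z$. Pushing out $X_1(N)\to X_0(N)$ along $\log$ gives an \'etale $\Z/p^t\Z$-torsor. Its image in coherent cohomology is the \emph{Shimura class}
\[
\fS=\fS_N\in H^1(X_0(N)_{\Z/p^t\Z},\cO)=\Hom(S_2(N),\Z/p^t\Z).
\]
It is killed by the Eisenstein ideal, and the involution $w_N$ acts on it by $-1$.

\subsection{The main results}
Let $g=\sum a_nq^n$ be a cuspidal newform of weight one, level $d$ and character $\chi$, and put $g^*=\sum\bar a_nq^n$. Let $\rho:G_\Q\to\GL_2(L)$ be its Artin representation, realised over a number field $L$ and normalised so that an arithmetic Frobenius $\sigma_N$ has trace $a_N$. Put $R=\cO_L[1/6d]$. We always assume that $N$ and $p$ do not divide $6d$. The derived Hecke operator at $N$ is measured by the pairing $\langle G,\fS\rangle\in R/p^t$, where
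\[
G=\Tr^{Nd}_N\bigl(g(z)g^*(Nz)\bigr)\in S_2(N;R).
\]

For a $2\times2$ matrix $Z$ write $Z^0=Z-\frac12\tr Z$. Let $\Ad$ be the $R$-span of the matrices $\rho(\sigma)^0$, with $G_\Q$ acting by conjugation, and let $H$ be the field it cuts out. The module
\[
U_g=\Hom_{R[G_\Q]}(\Ad,\cO_H^\times\otimes R)
\]
has rank one. If $\sigma_N$ is the Frobenius at a prime $\cN$ above $N$ and $u\in U_g$, then $u(\rho(\sigma_N)^0)$ is fixed by $\sigma_N$. Its reduction modulo $\cN$ is an element $\red_N(u)\in(\Z/N\Z)^\times\otimes R$, independent of $\cN$. The following is \cite[Conjecture 1.1]{DHRV}; inverting $d$ in $R$ only changes $m$.

\begin{conjecture}\label{conj}
There are an integer $m\ge1$ and $u_g\in U_g$ such that, for all $N$ and $p$,
\[
m\cdot\langle G,\fS\rangle=\log(\red_N(u_g))\quad\text{in }R/p^t.
\]
\end{conjecture}

Darmon, Harris, Rotger and Venkatesh \cite[Theorem 1.2]{DHRV} proved this for certain $\rho$ induced from a character $\psi_1$ of a quadratic field of odd discriminant $D$. They require $D$ to be prime and $\psi_1$ to be unramified if $D<0$, and the conductor of $\psi_1$ to divide $\sqrt D$ if $D>0$. Lecouturier \cite{Lec} allowed $D$ odd and $\psi_1/\psi_1'$ unramified, for $t=1$ and up to a sign depending on $N$ and $p$. Zhang \cite{Zh} proved the conjecture for all imaginary quadratic fields, and announced work on the real case. For exotic forms there is the numerical evidence of Marcil \cite{Mar}.

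\begin{theorem}\label{thmA}
Conjecture \ref{conj} holds, with $u_g\ne0$, whenever $\rho$ is induced from a real quadratic field.
\end{theorem}

Together with \cite{Zh}, this proves the conjecture for all dihedral forms. Our principal result concerns forms which are not theta series.

\begin{theorem}\label{thmB}
Suppose that $\Gal(H/\Q)\simeq A_4$, or that $\Gal(H/\Q)\simeq S_4$ and the cubic subfields of $H$ are totally real. Then there are an integer $m\ge1$, a nonzero $u_g\in U_g$, and a sign $\varepsilon_\fp=\pm1$ for each prime $\fp$ of $R$, such that
\[
m\cdot\langle G,\fS\rangle=\varepsilon_\fp\cdot\log(\red_N(u_g))\quad\text{in }R_\fp/p^t
\]
for all $N$ and $p$ and all $\fp\mid p$. In particular, the two sides of Conjecture \ref{conj} have the same square in $R/p^t$.
\end{theorem}

\begin{remark}
Neither theorem restricts the level or the character of $g$, and $\varepsilon_\fp$ does not depend on $N$. Theorem \ref{thmB} falls short of the conjecture in that we do not show $\varepsilon_\fp$ to be independent of $\fp$: the proof goes through central $L$-values, which only determine squares of periods. We also do not prove the conjecture for the other octahedral forms or for icosahedral forms. Their adjoint representations are not induced from characters of totally real fields.
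\end{remark}

\subsection{Outline of the paper}
Fix a nonzero $u\in U_g$ and put
\[
s_N=\langle G,\fS\rangle,\qquad r_N=\log(\red_N(u)).
\]
Chapter \ref{sec:rec} is a reduction step. It shows that $s_N$ and $r_N$ are proportional at each $\fp$, with some ratio $c_\fp\in L_\fp^\times$. The principle that Galois deformations impose such a reciprocity law on derived Hecke operators is due to Venkatesh \cite{V}, and the input in weight one is due to Calegari and Geraghty \cite{CG}. The substance of our theorems is that the local constants $c_\fp$ come from one algebraic number. To prove this we are free to choose convenient primes $N$ with $t\to\infty$.

Chapter \ref{sec:rm} treats real dihedral forms. Following \cite[\S3]{DHRV}, we write $G$ in terms of intersection numbers of closed geodesics. A lemma of Howe replaces the explicit local computations made there.

For the forms of Theorem \ref{thmB}, the representation $\Ad$ is induced from the character of a quadratic extension $K/F$, where $F$ is a totally real cubic field. The relative unit of $K$ defines a cycle $\gamma_K$ on a Shimura curve $X_F$ over $F$, with Jacobian $J_F$. There are two ingredients.
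\begin{itemize}
\item[(i)] For any homomorphism $\varphi:J_F\to J_0(N)$, Chapter \ref{sec:ex} relates $G$ to $\varphi(\gamma_K)$. It combines the formulas of Ichino and Waldspurger, as Lecouturier \cite{Lec} does for dihedral forms. The unknown degree of $\varphi$ is eliminated using the monodromy pairing at $N$, in the spirit of Ribet and Takahashi \cite{RT}.
\item[(ii)] Chapter \ref{sec:eis} constructs a $\varphi$ which matches the Shimura classes of the two curves. For this we show that, for suitable $N$, the Eisenstein Hecke algebra over $F$ is almost the same as the one over $\Q$. The method is modelled on the study of Mazur's Eisenstein ideal through deformations and Massey products in \cite{CE,WWE}.
\end{itemize}
Both theorems are deduced in Chapter \ref{sec:pf}.

\subsection{Notation}\label{notn}
We regard $\bar\Q$ as a subfield of $\C$. Superscripts $\pm$ denote eigenspaces and eigencomponents for complex conjugation. The Kummer cocycle of an algebraic number $\epsilon$, with values in $\Z_p(1)$, is written $[\epsilon]$; if $\epsilon$ is real, it is formed with the real $p$-power roots. We fix a generator $\zeta$ of $\Z_p(1)$.

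For $\gamma,\gamma'\in H_1(X_0(N)(\C),\Z)$ put
\[
\Theta(\gamma,\gamma')=\sum_{n\ge1}(\gamma\cdot T_n\gamma')q^n\in S_2(N).
\]
Let $\Psi$ be Rademacher's class function on $\SL_2(\Z)$. It changes sign under conjugation by an integral matrix of determinant $-1$. The formulas
\[
\kappa^+\smat{\ma}{\mb}{N\mc}{\md}=\log\ma,\qquad
\kappa^-\smat{\ma}{\mb}{N\mc}{\md}=\Psi\smat{\ma}{N\mb}{\mc}{\md}-\Psi\smat{\ma}{\mb}{N\mc}{\md}
\]
define classes $\kappa^\pm\in H^1(X_0(N)(\C),\Z/p^t\Z)^\pm$. They are called $\kappa_1^+$ and $\kappa_0^-$ in \cite{DHRV}. On closed cycles, the computation of $\Theta^*(\fS)$ in \cite[\S5.3]{DHRV} reads
\begin{equation}\label{dhrv}
\langle\Theta(\gamma,\gamma'),\fS\rangle=\pm\tfrac1{24}\bigl(\kappa^+(\gamma)\kappa^-(\gamma')-\kappa^-(\gamma)\kappa^+(\gamma')\bigr),
\end{equation}
with a sign that depends only on orientation conventions.

\section{Varying the prime $N$}\label{sec:rec}

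In this chapter we assume that $\rho$ is absolutely irreducible modulo every prime $\fp$ of $R$. This holds in Theorem \ref{thmB} because $\Gal(H/\Q)$ has order prime to $p$. It holds in Theorem \ref{thmA} because $\psi_1/\psi_1'$ takes the value $-1$ on complex conjugation.

\subsection{Test sequences}
Let $E/\Q$ be a finite Galois extension, unramified outside $6d$, through which $\rho$ factors. Let $\sigma\in\Gal(E/\Q)$ be such that $x:=u(\rho(\sigma)^0)\in\cO_{E^\sigma}^\times\otimes R$ is nonzero. Given $\fp\mid p$, put $\cG=G_{E(\mu_{p^\infty})}$.

\begin{lemma}\label{kummer}
The Kummer map $\cG\to\Hom(\cO_E^\times,\Z_p(1))$ is surjective. There is an integer $m_2\ge1$, independent of $\fp$, such that $\sigma$ has a lift $\tau\in G_{\Q(\mu_{p^\infty})}$ for which $[x](\tau)$ divides $m_2$ in $R_\fp$.
\end{lemma}

\begin{proof}
Since $p$ is unramified in $E$, we have $\Gal(E(\mu_{p^\infty})/\Q)=\Gal(E/\Q)\times\Z_p^\times$. As $H^1(\Z_p^\times,\mu_p)=0$, a unit of $E$ which is a $p$-th power in $E(\mu_{p^\infty})$ is already one in $E$. This gives the surjectivity. Choose an $R$-linear form on $\cO_E^\times\otimes R$ sending $x$ to a positive integer $m_2$. It is an $R_\fp$-combination of the forms $[\,\cdot\,](s)$ with $s\in\cG$, so some $[x](s)$ divides $m_2$. For any lift $\tau_0\in G_{\Q(\mu_{p^\infty})}$, one of $\tau_0$ and $s\tau_0$ then has the required property.
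\end{proof}

Note that $\tau$ may be multiplied by any element of the commutator subgroup of $\cG$. A \emph{test sequence} is a sequence of distinct primes $N$, with Frobenius elements $\sigma_N\in G_\Q$ that lift $\sigma$ and converge to such a $\tau$. Test sequences exist by the Chebotarev theorem, and $t\to\infty$ along them. By Euler's criterion, for each $n$ the class of $r_N$ modulo $p^n$ is eventually a unit multiple of $[x](\tau)$. Hence \emph{$r_N$ eventually divides $m_2$ at $\fp$.}

\subsection{Statement of the reciprocity law}

\begin{proposition}\label{prop:rec}
There is an integer $m\ge1$ with the following property. For each $\fp$ there is $c_\fp\in L_\fp^\times$ such that $mc_\fp\in R_\fp$ and
\[
m\,s_N=(mc_\fp)\,r_N\quad\text{in }R_\fp/p^t,\quad\text{for all }N.
\]
\end{proposition}

This follows from a statement about two primes.

\begin{proposition}\label{prop:two}
There is an integer $m_1\ge1$, depending only on $g$ and $u$, such that for distinct primes $N_1,N_2\equiv1\pmod{p^n}$ and $b_1,b_2\in R_\fp/p^n$,
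\[
b_1s_{N_1}+b_2s_{N_2}=0\quad\Longrightarrow\quad m_1(b_1r_{N_1}+b_2r_{N_2})=0.
\]
\end{proposition}

To deduce Proposition \ref{prop:rec}, choose a test sequence $N'$ along which $s_{N'}$ and $r_{N'}$ converge in $R_\fp$, say to $s$ and $r$. Then $r$ divides $m_2$. Taking $(N_1,N_2)=(N,N')$ and $(b_1,b_2)=(s_{N'},-s_N)$ gives $m_1(s\,r_N-r\,s_N)=0$ modulo $p^t$. So we may take $m=m_1m_2$ and $c_\fp=s/r$. If $s$ were zero, the choice $(b_1,b_2)=(1,0)$ with $N_1=N'$ would give $m_1r=0$, which is false.

\subsection{Proof of Proposition \ref{prop:two}}
Let $\cO$ be the unramified extension of $R_\fp$ generated by the $dN_1N_2$-th roots of unity, and put $A=\cO/p^n$. Conjugate $\rho$ into $\GL_2(R_\fp)$. By residual irreducibility, $\Ad\otimes\cO$ consists of all matrices of trace zero. Let $X=X_1(d)_A$, let $X_M$ be the curve of level $\Gamma_1(d)\cap\Gamma_0(M)$ over $A$, and let $\Tr_M$ be the trace from $X_M$ to $X$. Put $\omega_c=\omega(-\text{cusps})$ and $g^{(N)}=g(Nz)$. For $N=N_i$, which equals $1$ in $A$, the usual formulas become
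\begin{equation}\label{old}
U_Ng=a_Ng-\chi(N)g^{(N)},\qquad \Tr_Ng=2g,\qquad \chi(N)\Tr_Ng^{(N)}=\Tr_NU_Ng=a_Ng.
\end{equation}

Over $L$, the eigensystem of $g$ occurs once in $H^0(\omega_c)$ and once in $H^1(\omega_c)$, where it is dual to $g^*\in H^0(\omega)$. Clear the denominators of the corresponding projector, and multiply it by the square of the exponent of the torsion in $H^1(X_1(d)_R,\omega_c)$. This gives an integer $m_0\geq1$ and a polynomial $e$ in finitely many $T_\ell$ such that
\[
eg=m_0g,\qquad eH^0(X,\omega_c)\subset Ag,\qquad ey=0\ \text{ if }y\in H^1(X,\omega_c)\text{ and }\langle y,g^*\rangle=0.
\]
We prepare four such polynomials in advance, with the same $m_0$ and with disjoint sets of primes $\ell$. One of them avoids $N_1$, $N_2$ and $p$, so $m_0$ depends only on $g$.

\medskip\noindent\emph{Step 1: a weight one form of level $dN_1N_2$.}
Let $N=N_i$ and let $\pi:X_N\to X$ be the projection. We have $\pi^*\pi_*=1+\pi_{1*}\pi_2^*$, where $\pi_1,\pi_2$ are the two maps to $X_N$ from the curve classifying two distinct subgroups of order $N$. The Weil pairing gives $\pi_2^*\fS=-\pi_1^*\fS$. By the projection formula,
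\[
\pi^*\pi_*(v\cup\fS)=(2v-\Tr_Nv)\cup\fS\qquad\text{for }v\in H^0(X_N,\omega_c).
\]
Put $y_i=-\chi(N)\pi_*(g^{(N)}\cup\fS)$ and $g_i=(2U_N-a_N)g$. Then \eqref{old} gives $\pi^*y_i=g_i\cup\fS$. The Atkin--Lehner operator at $N$ takes $g\,g^{*(N)}$ to $\chi(N)g^{(N)}g^*$ and negates $\fS$. Hence
\begin{equation}\label{AL}
\langle g\,g^{*(N)},\fS\rangle=-\chi(N)\langle g^{(N)}g^*,\fS\rangle,
\end{equation}
and $\langle y_i,g^*\rangle$ equals $s_{N_i}$ times the degree of $X_1(d)\to X_0(d)$.

The classes $y_i$ have the Hecke eigenvalues of $g$ away from $dN_ip$. So the hypothesis gives $m_0\sum b_iy_i=e\sum b_iy_i=0$. After replacing $b_i$ by $m_0b_i$, we obtain $\sum b_ig_i\cup\fS_{N_i}=0$ in $H^1(X_{N_1N_2},\omega_c)$. The covering $X_1(dN_1N_2)\to X_{N_1N_2}$ is \'etale with group $\Delta=(\Z/N_1N_2\Z)^\times$. By Hochschild--Serre, $H^1(\Delta,H^0(\omega_c))$ injects into $H^1(X_{N_1N_2},\omega_c)$. There is therefore a Katz cusp form $h$ over $A$, of weight one and level $\Gamma_1(dN_1N_2)$, with
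\[
(\langle\delta\rangle-1)h=b_1\log_{N_1}(\delta)\,g_1+b_2\log_{N_2}(\delta)\,g_2\qquad(\delta\in\Delta).
\]

\medskip\noindent\emph{Step 2: a Galois cohomology class.}
Multiplying by $E_{p-1}^{p^{n-1}}$, we view weight one forms over $A$ as forms of weight $k=1+(p-1)p^{n-1}$. Let $\TT$ be the $\cO$-algebra generated by the $T_\ell$ and $\langle\ell\rangle$, for $\ell\nmid dN_1N_2p$, on $S_k(\Gamma_1(dN_1N_2),\cO)$, localised at the maximal ideal of $g$. We project all forms to this localisation. Let $\mathcal I$ be the kernel of the character $\TT\to A$ defined by $g$. There is a representation $\tilde\rho:G_\Q\to\GL_2(\TT)$, unramified outside $dN_1N_2p$, with $\tr\tilde\rho(\sigma_\ell)=T_\ell$ and $\tilde\rho\equiv\rho$ modulo $\mathcal I$.

For $T\in\mathcal I$, the weight one form $Th$ is fixed by $\Delta$. We may thus define $\lambda:\mathcal I\to A$ by
\[
e\Tr_{N_1N_2}(Th)=\lambda(T)\,g.
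\]
This map is $\TT$-linear, so it kills $\mathcal I^2$. Applying it entrywise gives a cocycle
\[
\xi(s)=\lambda\bigl(\tilde\rho(s)\rho(s)^{-1}-1\bigr)\in M_2(A).
\]
The representation with values in the Hecke algebra of Katz forms of weight one is unramified at $p$ (\cite[Theorem 3.11]{CG}, \cite[Theorem 1.1]{CS}). Hence $\xi$ is unramified outside $dN_1N_2$.

\medskip\noindent\emph{Step 3: ramification at $N=N_1$.}
Let $\iota$ be an element of inertia at $N$. Write $\bar\iota\in(\Z/N\Z)^\times$ for its image under the mod $N$ cyclotomic character. Put $l=\log\bar\iota$, $\ \mathsf n=\tilde\rho(\iota)-1$ and $P=\rho(\sigma_N)^0$. On $S_k(\Gamma_1(dN),\cO)$ we have
\begin{equation}\label{lg}
\tr\mathsf n=\langle\bar\iota\rangle-1,\qquad(\tilde\rho(\iota)-\langle\bar\iota\rangle)(\tilde\rho(\sigma_N)-U_N)=0,
\end{equation}
and $\mathsf n$ kills the forms of level prime to $N$. These identities can be checked in characteristic zero. They are trivial on forms that are old at $N$. For a form that is new at $N$, the local representation has an unramified quotient on which $\sigma_N$ acts by $U_N$, and $\iota$ acts on the kernel by $\langle\bar\iota\rangle$ \cite{Ca2}.

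Since $H^1$ vanishes in weight $k$, there are weight $k$ forms $h_i$ over $A$ of level $\Gamma_1(dN_i)$ with $(\langle\delta\rangle-1)h_i=\log_{N_i}(\delta)g$. The form $h_0=h-\sum b_i(2U_{N_i}-a_{N_i})h_i$ is fixed by $\Delta$, so $\Tr_{N_1N_2}(\mathsf nh_0)=\mathsf n\Tr_{N_1N_2}(h_0)=0$. Also $\mathsf nh_2=0$. Therefore
\[
\xi(\iota)\,g=2b_1\,eZ,\qquad\text{where }Z=\Tr_N\bigl(\mathsf n(2U_N-a_N)h_1\bigr).
\]
Put $Y=\Tr_N(\mathsf nh_1)$. Its entries are killed by every $T\in\mathcal I$, because $TY=\mathsf n\Tr_N(Th_1)=0$. Applying \eqref{lg} to $h_1$ and using \eqref{old}, we find
\[
\tr Y=2l\,g,\qquad\Tr_N(\mathsf nU_Nh_1)=Y\rho(\sigma_N)-2lP\,g,\qquad\text{so}\qquad Z=2YP-4lP\,g.
\]
If $P=0$, then $\xi(\iota)=0$. Otherwise $P^2$ is one of finitely many nonzero scalars, and
\[
\tr(\xi(\iota)P)=-8m_0b_1lP^2.
\]
Since $N=1$ in $A$, the relation between Frobenius and tame inertia shows that $\xi(\iota)$ commutes with $P$. The identity $ST+TS=\tr(ST)$ for matrices of trace zero then gives $2P^2\xi(\iota)^0=\tr(\xi(\iota)P)P$. In both cases
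\begin{equation}\label{ram}
m'\xi(\iota)^0=-4m'm_0\,b_1\log(\bar\iota)\,\rho(\sigma_N)^0,
\end{equation}
with an integer $m'\ge1$ depending only on $g$. The same holds at $N_2$.

\medskip\noindent\emph{Step 4: Artin reciprocity.}
The restriction of $\xi^0$ to $G_H$ is a homomorphism. Write $u=\sum\epsilon_j\otimes\lambda_j$, with $\epsilon_j\in\cO_H^\times$ and with linear forms $\lambda_j$ on $\Ad$. The quantities $m'\sum_j\lambda_j(\xi^0(\mathrm{rec}_w\,\epsilon_j))$, taken over all places $w$ of $H$, add up to zero. They vanish for $w\nmid dN_1N_2$. For $w\mid d$ they are killed by the order of the multiplicative group of the residue field. For $w\mid N_i$, the mod $N_i$ cyclotomic character sends $\mathrm{rec}_w\,\epsilon$ to the inverse of the norm of $\epsilon \bmod w$. By \eqref{ram}, the places above $N_i$ thus contribute $4m'm_0[H:\Q]\,b_ir_{N_i}$. This proves the proposition. \qed

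\section{A trace identity for indefinite theta series}\label{sec:rm}

In this chapter $\rho$ is induced from a ray class character $\psi_1$ of a real quadratic field $K\subset\R$. We write $\mathfrak o$ for the ring of integers of $K$ and $x\mapsto x'$ for its conjugation.

\subsection{Setup on Heegner cycles}
Let $M$ be a power of $d$, and let $\epsilon\equiv1\pmod M$ be a totally positive unit other than $1$. We consider only primes of the form
\begin{equation}\label{Npi}
N=-\pi\pi',\qquad\pi\in1+M\mathfrak o,\quad\pi>0>\pi'.
\end{equation}
Let $\alpha:K\to M_2(\Q)$ be an embedding with $\alpha(M\mathfrak o)\subset M_2(\Z)$. Choose $k\in\SL_2(\Z)$ carrying $\alpha(\pi)\Z^2$ to $\Z\oplus N\Z$. Then $k\alpha(\epsilon)k^{-1}$ lies in $\Gamma_0(N)$, and we denote its homology class by $\gamma_\alpha$.

The upper left entry of this matrix gives the action of $\epsilon$ on $\alpha(\pi)\Z^2/N\Z^2$, so it is $\epsilon$ modulo $\pi'$. Moreover $k\alpha(\pi)=\smat100Nk_1$ with $k_1\in\GL_2(\Z)$ of determinant $-1$. The second matrix in the definition of $\kappa^-$, namely $\smat{\ma}{N\mb}{\mc}{\md}$, is then $k_1\alpha(\epsilon)k_1^{-1}$. Therefore
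\begin{equation}\label{kappaRM}
\kappa^+(\gamma_\alpha)=-\log(\epsilon\bmod\pi),\qquad\kappa^-(\gamma_\alpha)=-2\Psi(\alpha(\epsilon)).
\end{equation}

\subsection{Statement of the trace identity}

\begin{theorem}\label{thm:rm}
There exist $M$, $\epsilon$, finitely many pairs of embeddings $(\alpha_j,\beta_j)$ as above, and constants $C_j\in\bar\Q$, such that for all primes \eqref{Npi},
\[
G=\sum_jC_j\,\Theta(\gamma_{\alpha_j},\gamma_{\beta_j}).
\]
\end{theorem}

The local input is a case of a result of Howe \cite{Ho}. We include a proof that is also valid for $\ell=2$.

\begin{lemma}\label{howe}
Let $(V,\mathsf q)$ be a quadratic space over $\Q_\ell$ of dimension four and square discriminant. In the Weil representation, every Schwartz function on $V$ fixed by $\SL_2(\Z_\ell)$ is a linear combination of characteristic functions of even unimodular lattices.
\end{lemma}

\begin{proof}
Suppose that $V$ is anisotropic. An invariant function is supported on the lattice $\Lambda=\{\mathsf q\in\Z_\ell\}$, and so is its Fourier transform. It is thus periodic under the dual lattice, which is strictly larger than $\Lambda$. Hence it vanishes.

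Otherwise $V=W\oplus W^*$ with $W=\Q_\ell^2$. A partial Fourier transform identifies the Weil representation with the Schwartz functions on $W^2=M_2(\Q_\ell)$, with $\SL_2$ acting by right translation. For a lattice $\Lambda_0\subset W$ and $b\in\Q_\ell$, the lattice
\[
\{(x,y):x\in\Lambda_0,\ y-b\det(x,\cdot)\in\Lambda_0^*\}
\]
is even unimodular. Its characteristic function is transformed into a multiple of
\[
1_{\Lambda_0}(x_1)\,1_{\Lambda_0}(x_2)\,\mathbf e(b\det(x_1,x_2)),
\]
where $\mathbf e$ is the additive character. These functions span an algebra and have no common zero. They separate the $\SL_2(\Z_\ell)$-orbits, since an orbit is determined by the determinant and the $\Z_\ell$-span of the columns. As they are locally constant with compact support, they span all invariant Schwartz functions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rm}}
Let $\fa$ and $\fb$ run through representatives, prime to $d$, of the narrow ideal classes. Since $\psi_1$ has mixed signature, we have Hecke's expression
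\[
g=\sum_\fa\ \sum_{x\in\fa/\epsilon^\Z,\ xx'>0}\phi_\fa(x)\sgn(x)\,q^{xx'/\Nm\fa},
\]
with functions $\phi_\fa:\fa/d\fa\to\bar\Q$. In the corresponding expression for $g^*(Nz)$, multiply the variable of summation by $\pi$. This changes neither its sign nor its class modulo $d$. It follows that $g(z)g^*(Nz)$ is a sum, over the pairs $(\fa,\fb)$, of series
\[
\theta(\Phi)=\sum_{\substack{(x,y)\in V/(\epsilon^\Z\times\epsilon^\Z)\\ xx'>0>yy'}}\Phi(x,y)\sgn(xy)\,q^{\mathsf q(x,y)},\qquad V=K\oplus K,\quad \mathsf q=\frac{xx'}{\Nm\fa}-\frac{yy'}{\Nm\fb}.
\]
Here $\Phi$ is a Schwartz function on the finite ad\`eles of $V$. Its component at $d$ is independent of $N$. Away from $d$ it is the characteristic function of $\fa\oplus\pi\fb$.

The map $\Phi\mapsto\theta(\Phi)$ is equivariant for the Weil representation \cite[\S3.5]{DHRV}. The trace to level $N$ therefore replaces $\Phi$ by a fixed multiple of its average over $\prod_{\ell\mid d}\SL_2(\Z_\ell)$. Apply Lemma \ref{howe}, and replace $\epsilon$ by a suitable power. We find that $G$ is a $\bar\Q$-linear combination, independent of $N$, of series $\theta(1_{\Lambda(\pi)})$. Here $\Lambda\subset V$ is an even unimodular lattice, independent of $N$ and equal to $\fa\oplus\fb$ away from $d$, and $\Lambda(\pi)$ is obtained by replacing $\fb$ with $\pi\fb$ at $N$.

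Fix such a $\Lambda$. It has signature $(2,2)$, so it is isometric to $(M_2(\Z),\det)$. The form $\mathsf q$ is a multiple of the norm form of a quaternion algebra $K\oplus Kj$, which must then be split. Every similitude of $M_2(\Q)$ has the form $Z\mapsto Z_1ZZ_2$, up to transposition. We can therefore identify $\Lambda$ with $M_2(\Z)$ in such a way that
\[
\alpha(a)\,(x,y)\,\beta(b)=(abx,\,ab'y)\qquad(a,b\in K)
\]
for two embeddings $\alpha,\beta$. They are integral away from $d$. Enlarge $M$ so that they carry $M\mathfrak o$ into $M_2(\Z)$, and replace $\epsilon$ by a power accordingly. Since $\alpha(\pi)^{-1}(x,y)\beta(\pi)=(x,\pi'y/\pi)$, we have
\[
\Lambda(\pi)=\{Z\in M_2(\Z):Z\beta(\pi)\Z^2\subset\alpha(\pi)\Z^2\}.
\]

Let $\ell_\alpha,\ell_\beta$ be the oriented axes of $\alpha(\epsilon),\beta(\epsilon)$ in the upper half-plane. For $n$ prime to $N$, unfolding as in \cite[\S3.7]{DHRV} gives $\gamma_\alpha\cdot T_n\gamma_\beta=\sum_Z\ell_\alpha\cdot Z\ell_\beta$. The sum is over the $Z\in\Lambda(\pi)$ of determinant $n$, modulo $\pm1$, $\alpha(\epsilon)$ and $\beta(\epsilon)$. Diagonalise $\alpha$ and $\beta$ over $\R$. Then $Z=\smat{\ma}{\mb}{\mc}{\md}$, where $\ma,\md,\mb,\mc$ are fixed multiples of $x,x',y,y'$, with $\ma\md=xx'/\Nm\fa$ and $\mb\mc=yy'/\Nm\fb$. The geodesic $(\mb/\md,\ma/\mc)$ crosses $(0,\infty)$ exactly when $xx'>0>yy'$, and the sign of the crossing is a fixed sign times $\sgn(xy)$.

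Thus $\theta(1_{\Lambda(\pi)})$ and $\pm\Theta(\gamma_\alpha,\gamma_\beta)$ have the same coefficients of index prime to $N$, with a sign independent of $N$. They are equal, since there are no forms of weight two and level one. \qed

\section{A trace identity for exotic forms}\label{sec:ex}

In this chapter and the next, $g$ is as in Theorem \ref{thmB}. The group $\Gal(H/\Q)$ acts on $\Ad\otimes L$ by signed permutation matrices. Hence
\[
\Ad\otimes L\simeq\Ind_F^\Q\eta_K,
\]
where $F$ is a totally real cubic field and $\eta_K$ is the character of a quadratic extension $K/F$. Complex conjugation fixes only a line in $\Ad$, so exactly one real place of $F$ splits in $K$. After conjugating, we may assume that this place is the inclusion $F\subset\R$.

We consider only primes $N$ that are \emph{inert in $F$ and in $\Q(i)$}. The Frobenius at $N$ then has order three in $\Gal(H/\Q)$. So the prime $\fN=N\cO_F$ splits in $K$, and it is inert in $F(i)$.

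\subsection{Setup on Shimura curves}\label{sec:shim}
Let $B$ be the quaternion algebra over $F$ ramified exactly at the two other real places. Embed $K$ in $B$, and let $\mathcal R\supset\cO_K$ be an Eichler order of level $\fN$. Let $X_F$ be the Shimura curve over $F$ with
\[
X_F(\C)=B^\times\backslash(\C-\R)\times\hat B^\times/\hat F^\times\hat{\mathcal R}^\times.
\]
Complex conjugation acts by $(z,b)\mapsto(\bar z,b)$ \cite{MS}. Put $J_F=\Pic^0(X_F)$ and $J=J_0(N)$. Their real homology carries the Euclidean norm defined by the principal polarisation.

We recall the reduction of $X_F$ from \cite{Ca1,Ja,Raj}. The variety $J_F$ has good reduction outside $\fN$. The fibre of $X_F$ at $\fN$ consists of two copies of the curve of level one, crossing at the set of supersingular points
\[
\cE_F=B'^\times\backslash\hat B'^\times/\hat F^\times\hat{\mathcal R}'^\times.
\]
Here $B'$ is the totally definite algebra of discriminant $\fN$, and $\mathcal R'$ is a maximal order. Give $\Div(\cE_F)$ the pairing $\langle e,e'\rangle=w_e\delta_{ee'}$, where $w_e$ is the order of the stabiliser of $e$ in $B'^\times/F^\times$. The character group $\XX_F$ of the toric part of $J_F$ at $\fN$ consists of the divisors of degree zero on each connected component. The restriction of $\langle\ ,\ \rangle$ to $\XX_F$ is the monodromy pairing. Let $\YY_F=\Hom(\XX_F,\Z)$ be the cocharacter group, with the dual norm. The pairing gives a Hecke-equivariant map $\Div(\cE_F)\to\YY_F$, by which we view divisors as cocharacters. The analogous objects for $X_0(N)$ are written $\cE$, $\XX$ and $\YY$.

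A newform $f\in S_2(N)$ has a base change $f_F$ to $F$ \cite{La,JPSS}. It is a Hilbert newform of parallel weight two, level $\fN$ and trivial character. A subscript $f$ on a cycle or a cocharacter denotes its projection to the eigenspace of $f$ or of $f_F$. For $h\in S_2(N)$ we write $h=\sum_fh_f\cdot f$.

\subsection{Four Heegner cycles}\label{sec:cycles}
Let $\eta$ be the character of $\Q(i)$, and define $\varrho$ by $\eta\otimes\Ind_F^\Q1=\eta\oplus\varrho$.
\begin{enumerate}
\item Let $x\in\Div(\cE)$ be the point with $j=1728$.
\item Embed $\cO_{F(i)}$ in $\mathcal R'$. Let $x_F\in\Div(\cE_F)$ be the sum of the images of the elements of $\Pic(\cO_{F(i)})/\Pic(\cO_F)$. Its degree is a positive integer independent of $N$.
\item Let $z_0$ lie on the geodesic stabilised by $(K\otimes_F\R)^\times$. Let $\gamma_K\in H_1(X_F(\C),\Z)$ be the image, under $(a,b)\mapsto(az_0,b)$, of the compact one-dimensional group
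\[
K^\times\backslash(K\otimes_F\R)^\times\times\hat K^\times/\R^\times\hat F^\times\hat\cO_K^\times
\]
with an invariant orientation. Complex conjugation acts by a translation of this group, so it fixes $\gamma_K$.
\item If $F$ is cyclic, then $\varrho=\psi\oplus\bar\psi$ for an odd Dirichlet character $\psi$, of conductor $n_\psi$ say. Put $\gamma_\psi=\sum_{a\bmod n_\psi}\psi(a)\{0,a/n_\psi\}$.

If $F$ is not cyclic, then $\varrho$ is induced from a totally odd ring class character $\psi$ of the real quadratic resolvent of $F$. The prime $N$ splits in that field; let $\mathfrak n$ be a prime above it. Let $\fa$ run through the narrow ideal classes of the order whose conductor is that of $\psi$. Let $\gamma_\fa$ be the class of the fundamental totally positive unit of the order, acting on the oriented lattices $\fa\supset\fa\mathfrak n$. Put $\gamma_\psi=\sum\psi(\fa)\gamma_\fa$.

In both cases $\gamma_\psi\in H_1(X_0(N)(\C),\bar\Q)^-$.
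\end{enumerate}

\subsection{Statement of the trace identity}

\begin{theorem}\label{thm:ex}
There is a polynomial $Q\in\bar\Q[T_\ell:\ell\mid d]$, independent of $N$, such that for every $\varphi\in\Hom_F(J_F,J)$ and every newform $f\in S_2(N)$,
\begin{equation}\label{main}
|G_f|^2\,\|(\varphi x_F)_f\|^2=Q(f)\,\bigl|\Theta(\varphi\gamma_K,\gamma_\psi)_f\bigr|^2\,\|x_f\|^2.
\end{equation}
Here $Q(f)$ is the value of $Q$ at $T_\ell=a_\ell(f)$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:ex}}
All $L$-functions below are evaluated at the centre. Petersson products $(\ ,\ )$ are taken at level $N$ or $\fN$, and are not divided by the volume.

We use Ichino's formula \cite{Ich} in the classical form given by Collins \cite[\S\S2.1--2.3]{Co}:
\[
(N+1)^{-2}\,|(G,f)|^2=C\,N^{-1}L(f\times g\times g^*)\prod_{\ell\mid Nd}I_\ell.
\]
Here $C$ depends only on $g$, and the local factor $I_\ell$ is written $\mathcal E_\ell I_\ell^*$ in \emph{loc.\ cit.} At $N$ it was computed by Woodbury, and equals $N^{-1}(1+N^{-1})^{-2}$ \cite[\S2.2]{Co}. So the factors involving $N$ cancel.

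For $\ell\mid d$, write $a_\ell(f)=\ell^{1/2}(\ell^s+\ell^{-s})$. By \cite[Lemma 3.4.2]{MV}, $I_\ell$ is a constant times a product of two local Rankin--Selberg integrals for $g\times g^*$, at $\frac12+s$ and $\frac12-s$, each divided by its $L$-factor. It is thus a Laurent polynomial in $\ell^s$, depending only on $g$. It is invariant under $s\mapsto-s$, hence a polynomial in $a_\ell(f)$. We conclude that
\begin{equation}\label{ichino}
(f,f)^2\,|G_f|^2=Q_0(f)\,L(f)\,L(f\otimes\Ad)
\end{equation}
for a complex polynomial $Q_0$ independent of $N$.

The explicit Waldspurger formula of Cai, Shu and Tian \cite[Theorem 1.8]{CST} expresses a central value as a Petersson norm times the squared norm of the projected toric cycle. When the level is prime to the discriminant of the quadratic extension and to the conductor of the character, its constant does not involve the level. For our four cycles it gives
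\begin{align*}
L(f)\,L(f\otimes\eta)&=C_1\,(f,f)\,\|x_f\|^2,\\
L(f_F)\,L(f\otimes\eta)\,L(f\otimes\varrho)&=C_2\,(f_F,f_F)\,\|x_{F,f}\|^2,\\
L(f_F)\,L(f\otimes\Ad)&=C_3\,(f_F,f_F)\,\|\gamma_{K,f}\|^2,\\
L(f\otimes\varrho)&=C_4\,(f,f)\,\|\gamma_{\psi,f}\|^2,
\end{align*}
with constants $C_i>0$ independent of $N$ and $f$. (For cyclic $F$, the last line is the usual expression of $|L(f\otimes\psi)|^2$ by modular symbols.) Multiply \eqref{ichino} by the second line and compare with the product of the other three. With $Q=Q_0C_1C_3C_4/C_2$, this gives
\begin{equation}\label{premain}
|G_f|^2\,\|x_{F,f}\|^2=Q(f)\,\|\gamma_{K,f}\|^2\,\|\gamma_{\psi,f}\|^2\,\|x_f\|^2.
\end{equation}

Now we bring in $\varphi$. Every endomorphism of $J$ over $\bar\Q$ lies in the rational Hecke algebra \cite{Ri}. In view of \cite{Fa}, distinct newforms $f$ therefore have distinct base changes. By the Eichler--Shimura relation, $\varphi$ commutes with the projections indexed by $f$. Let $\varphi^\dagger:J\to J_F$ be the dual homomorphism. The Hecke operator $\varphi\varphi^\dagger$ acts on the $f$-eigenspace by a scalar $\mu_f\ge0$.

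The map $\varphi^\dagger$ is the adjoint of $\varphi$ for the Euclidean structures on homology. It is also the adjoint for the monodromy pairings, by their functoriality \cite[Exp.~IX]{SGA7}; here we use that $F_\fN/\Q_N$ is unramified. The source and target eigenspaces have equal dimension, so
\[
\|(\varphi\gamma_K)_f\|^2=\mu_f\|\gamma_{K,f}\|^2,\qquad\|(\varphi x_F)_f\|^2=\mu_f\|x_{F,f}\|^2,
\]
with \emph{the same} factor $\mu_f$. The vectors $(\varphi\gamma_K)_f$ and $\gamma_{\psi,f}$ lie on the two eigenlines of complex conjugation, which are exchanged by the complex structure. Hence
\[
\|(\varphi\gamma_K)_f\|\,\|\gamma_{\psi,f}\|=|(\varphi\gamma_K)_f\cdot\gamma_{\psi,f}|=|\Theta(\varphi\gamma_K,\gamma_\psi)_f|.
\]
Multiplying \eqref{premain} by $\mu_f$ gives \eqref{main}.

It remains to make $Q$ algebraic. As $N$, $\varphi$ and $f$ vary, the identities \eqref{main} are linear equations for the coefficients of $Q$, and they are defined over $\bar\Q$. They persist when we apply a $\bar\Q$-linear projection $\C\to\bar\Q$ to those coefficients. \qed

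\section{The Eisenstein ideal under cubic base change}\label{sec:eis}

\subsection{The Shimura class of $X_F$}
Consider the character of $\hat F^\times\hat{\mathcal R}^\times$ given on the component at $\fN$ by
\[
\smat{\ma}{\mb}{\mc}{\md}\longmapsto\tfrac12\log\Nm_{\F_{N^3}/\F_N}(\ma/\md)\in\Z/p^t\Z.
\]
It defines a covering of $X_F$ over $F$. This covering is \'etale: an element of order $p$ in $B^\times/F^\times$ would force $\Q(\mu_p)^+\subset F$, whereas $p\geq5$ is unramified in $F$. We obtain a $G_F$-invariant homomorphism
\[
\kappa_F:T_pJ_F=H_1(X_F(\C),\Z_p)\longrightarrow\Z/p^t\Z,
\]
on which $T_{\mathfrak l}$ acts by $1+\Nm\mathfrak l$ for $\mathfrak l\ne\fN$. The same construction over $\Q$ gives $\kappa^+$.

Take for $E$ the compositum of $\Q(i)$, the field cut out by $\rho$, and either $\Q(\mu_{n_\psi})$ or the narrow ring class field used in \S\ref{sec:cycles}(4). The field $H$ has no imaginary quadratic subfield. So we can fix $\sigma\in\Gal(E/\Q)$ which is nontrivial on $\Q(i)$ and has order three on $H$. Since $\Ad$ is irreducible, $u$ is injective and $u(\rho(\sigma)^0)\ne0$. The aim of this chapter is the following result.

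\begin{theorem}\label{thm:phi}
For each $\fp$ there are a test sequence for $(E,\sigma)$ and an integer $e\ge0$ such that, for every $N$ in the sequence, some $\varphi\in\Hom_F(J_F,J)$ satisfies
\[
\kappa^+\circ\varphi=p^{2e}\kappa_F.
\]
\end{theorem}

We use the following results of Mazur \cite[Ch.~II, \S\S9, 15--18]{Maz}. Let $\TT$ now denote the cuspidal Hecke algebra of weight two and level $N$, completed at the Eisenstein maximal ideal $\mathfrak m$ above $p$. Let $I\subset\TT$ be the Eisenstein ideal. Then $\TT/I=\Z/p^t\Z$. If a prime $\ell\nmid Np$ is not $1$ modulo $p$ and is not a $p$-th power modulo $N$, then $\varpi=T_\ell-\ell-1$ generates $I$, and $\TT=\Z_p[\varpi]$. Put $\HH=(T_pJ)_{\mathfrak m}$. The modules $\HH^\pm$ and $S_2(N)_{\mathfrak m}$ are free of rank one over $\TT$. Computing the determinant of $\varpi$, we also see that
\begin{equation}\label{index}
\#(\Lambda/I\Lambda)=p^t\quad\text{for every $\TT$-lattice $\Lambda$ in a free $\TT[1/p]$-module of rank one.}
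\end{equation}
In particular $\HH^+\cap\ker\kappa^+=I\HH^+$.

\subsection{Vanishing cycles}
Fix a prime $\cN$ of $\bar\Q$ above $N$. Let $\iota\in G_F$ be an element of its inertia group which maps to $\zeta\in\Z_p(1)$. The toric parts of the reductions give inclusions $\YY\otimes\Z_p(1)\subset T_pJ$ and $\YY_F\otimes\Z_p(1)\subset T_pJ_F$, compatible with homomorphisms \cite[Exp.~IX]{SGA7}.

\begin{lemma}\label{vanish}
There is a unit $\upsilon\in(\Z/p^t\Z)^\times$ such that
\[
\kappa^+(y\otimes\zeta)=\upsilon\deg y\quad(y\in\Div\cE),\qquad\kappa_F(y\otimes\zeta)=\pm\upsilon\deg y\quad(y\in\Div\cE_F).
\]
\end{lemma}

\begin{proof}
Put $q=N^3$. Add an auxiliary level prime to $N$, small enough to remove the stabilisers. The map to $X_F$ has local degree $w_e$ above $e\in\cE_F$. So $e\otimes\zeta$ is the image of the vanishing cycle at a point above $e$.

The completed strict local ring at that point classifies deformations of a formal $\cO_{F_\fN}$-module $\mathcal F$ of height two, together with a submodule $C$ of order $q$. It has the form $W[[a,b]]/(ab-N)$. Up to units, $C$ and $\mathcal F[N]/C$ have equations $X^q=aX$ and $Y^q=bY$, with $\F_q^\times$ acting by the Teichm\"uller character \cite{Ca1,Ja}. The covering with group $\F_q^\times\times\F_q^\times$ that trivialises these two modules is thus obtained by extracting $(q-1)$-th roots of $a$ and $b$.

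Write $\zeta_n\in\mu_n$ for the image of $\zeta\in\Z_p(1)\subset\hat\Z(1)$. The vanishing cycle multiplies the two roots by $\zeta_{q-1}$ and $\zeta_{q-1}^{-1}$. Up to a sign that depends only on conventions, we get
\[
\kappa_F(e\otimes\zeta)=\tfrac12\log\Nm(\zeta_{q-1}^2)=\log\zeta_{N-1}.
\]
The same computation with $q=N$ applies to $X_0(N)$ and gives the same value.
\end{proof}

The module $\YY\otimes\Z_p$ is the quotient of $\Div(\cE)\otimes\Z_p$ by $\sum e/w_e$, which has degree $(N-1)/12$. So the degree induces an isomorphism $\YY_{\mathfrak m}/\XX_{\mathfrak m}\simeq\TT/I$. By \eqref{index} and Nakayama's lemma, $\XX_{\mathfrak m}=I\YY_{\mathfrak m}$ and $\YY_{\mathfrak m}$ is free of rank one over $\TT$.

\begin{lemma}\label{saturate}
The map $y\mapsto(\iota y)^+$ is an isomorphism of $\HH^-$ onto $I\HH^+$.
\end{lemma}

\begin{proof}
By the Picard--Lefschetz formula, $\iota-1$ is, up to sign, the composite $\HH\to\XX_{\mathfrak m}\subset\YY_{\mathfrak m}\to\HH$. Lemma \ref{vanish} and Nakayama's lemma show that $\YY_{\mathfrak m}\to\HH/\HH^-=\HH^+$ is an isomorphism. Its dual under the Weil pairing is $\HH^-\to\XX_{\mathfrak m}$, which is therefore an isomorphism too. Now use $\XX_{\mathfrak m}=I\YY_{\mathfrak m}$.
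\end{proof}

\subsection{The cotangent space over $F$}
Consider the $\Z_p$-subalgebra of $\Z_p\times\End(T_pJ_F)$ generated by the elements $(1+\Nm\mathfrak l,T_{\mathfrak l})$ for $\mathfrak l\nmid Np$. Let $\bT$ be the local factor through which the first projection factors, and let $\bI=\ker(\bT\to\Z_p)$. The ring $\bT$ is reduced and finite flat over $\Z_p$.

\begin{proposition}\label{tangent}
There are a test sequence and an integer $e\ge0$ such that $\#(\bI/\bI^2)\le p^{t+e}$ for all $N$ in the sequence.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the sequence.}
Let $\epsilon_1,\epsilon_2$ be fundamental units of $F$. The group $H^2(\cO_F[1/p],\Z_p(2))$ is finite \cite{So}. Let $h\geq1$ be an integer that kills this group and the class group of $F$. Choose continuous cochains $w_{ij}:G_F\to\Z_p(2)$, factoring through the maximal extension unramified outside $p\infty$, such that
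\[
\partial w_{ij}=h\,[\epsilon_i]\cup[\epsilon_j].
\]
Let $w$ be the matrix $(w_{ij})$. We claim that the element $\tau$ of Lemma \ref{kummer} can be chosen with
\begin{equation}\label{heis}
\det w(\tau^3)\ne0.
\end{equation}

For $z$ in the commutator subgroup of $\cG$ and $s\in G_F$, we have $w(zs)=w(z)+w(s)$. If $z=s_1s_2s_1^{-1}s_2^{-1}$ with $s_1,s_2\in\cG$, then
\[
w_{ij}(z)=-h\bigl([\epsilon_i](s_1)[\epsilon_j](s_2)-[\epsilon_i](s_2)[\epsilon_j](s_1)\bigr).
\]
It follows that $w((z^n\tau)^3)=w(\tau^3)+nS$, where $S=\sum_{k=0}^2w(\tau^kz\tau^{-k})$ is alternating. The entry $S_{12}$ is $-h$ times the Kummer pairing of $s_1\wedge s_2$ with
\[
\sum_{k=0}^2\tau^{-k}(\epsilon_1\wedge\epsilon_2)\in\textstyle\bigwedge^2(\cO_E^\times\otimes\Q).
\]
This element is nonzero. To see it, apply the map $\epsilon\mapsto(\ln|\tau^k\epsilon|)_{k=0,1,2}$ from $\cO_H^\times$ to $\R^3$. It turns $\tau$ into a cyclic shift, and takes $\epsilon_1,\epsilon_2$ to a basis of the plane of trace zero. The shift has determinant $1$ on that plane, so the three terms have the same nonzero image. By Lemma \ref{kummer} we can choose $s_1,s_2$ with $\det S\ne0$. Then \eqref{heis} holds for $z^n\tau$, for some integer $n$.

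Fix a test sequence converging to such a $\tau$. Below, ``bounded'' means bounded independently of $N$, and we discard finitely many terms when necessary.

\medskip\noindent\emph{Step 2: matrix coefficients.}
Let $\nu$ be the $p$-adic cyclotomic character. The eigensystems of $\bT$ give a representation
\[
\smat{\ma}{\mb}{\mc}{\md}:G_F\longrightarrow\GL_2(\bT[1/p])
\]
of determinant $\nu$, equal to $\nu\oplus1$ on the Eisenstein factor. It is unramified outside $Np$, inertia at $\fN$ acts unipotently, and above $p$ it comes from $p$-divisible groups \cite{Ca1,Ca2}. Choose the basis so that complex conjugation is $\smat{-1}001$.

Then $\ma$ and $\md$ take values in $\bT$, and are congruent to $\nu$ and $1$ modulo $\bI$. Let $\cB$ and $\cC$ be the $\bT$-modules generated by the values of $\mb$ and $\mc$. We have $\cC\cB\subset\bI$. Put
\[
\bar\cB=\cB/\bI\cB,\qquad\bar\cC=\cC/\bI\cC,\qquad D=\bI/\bI^2.
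\]
These are finite groups. Multiplication gives a pairing $\bar\cC\otimes\bar\cB\to D$, whose image we call $D_0$. The functions $\mb$ and $\mc/\nu$ reduce to cocycles $b$ and $c$ with values in $\bar\cB(1)$ and $\bar\cC(-1)$. The function $\md-1$ reduces to a cochain $\delta$ with values in $D$, and
\begin{equation}\label{ddelta}
\partial\delta=-c\cup b.
\end{equation}

A coboundary with values in an odd twist of a trivial module is zero if it vanishes on complex conjugation. So the images of $b$ and $c$ in any nonzero quotient of $\bar\cB$ and $\bar\cC$ are nontrivial classes. The groups $H^1(\cO_F[1/Np],\F_p(\pm1))$ have bounded dimension. Hence $\bar\cB$, $\bar\cC$ and $D_0$ have a bounded number of generators.

Let $v\mid p$. Since $F_v/\Q_p$ is unramified, the results of Raynaud \cite{Ray} apply. They show that each factor of our representation has an unramified quotient of rank one at $v$. Take $s_0$ in the inertia group with $\nu(s_0)=-1$. The quotient map is proportional to the second row of the matrix of $s_0+1$. So it is given by the row $(y,1)$, where $y=\mc(s_0)/(\md(s_0)+1)\in\cC$. Thus $\md+y\mb$ is an unramified character of $G_{F_v}$, and $y\ma+\mc=(\md+y\mb)y$. Reducing, we obtain
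\begin{equation}\label{atp}
c=\partial y\ \text{ on }G_{F_v},\qquad\delta+yb\ \text{ is an unramified homomorphism on }G_{F_v}.
\end{equation}

\medskip\noindent\emph{Step 3: the classes $b$ and $c$.}
Put $c_0=c(\iota)$. Modulo $c_0$, the class of $c$ is unramified outside $p$, and it is locally trivial above $p$ by \eqref{atp}. By Poitou--Tate duality, the group of such classes with values in $\Q_p/\Z_p(-1)$ is dual to a subgroup of $H^2(\cO_F[1/p],\Z_p(2))$. Therefore
\begin{equation}\label{Cgen}
h\bar\cC\subset\Z_p\,c_0.
\end{equation}

The lattice $\cB\oplus\bT$ is Galois stable. For large $n$, its quotient modulo $(\bI,p^n)$ is the extension of $\Z/p^n\Z$ by $\bar\cB(1)$ with class $b$. This extension is finite flat above $p$. By \cite{Ray}, the element $b\in H^1(F,\bar\cB(1))=F^\times\otimes\bar\cB$ therefore has trivial valuation above $p$, as it does at all other primes except $\fN$. So $hb$ comes from $\cO_F[1/N]^\times\otimes\bar\cB$:
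\begin{equation}\label{Bgen}
hb=[N]\,b_0+\beta,\qquad\beta=[\epsilon_1]\,b_1+[\epsilon_2]\,b_2,\qquad b_0,b_1,b_2\in\bar\cB.
\end{equation}
This is an equality of cocycles, since both sides vanish on complex conjugation. In particular $b_0=hb(\iota)$. As $\iota$ acts unipotently, $\mb(\iota)\mc(\iota)=(\ma(\iota)-1)(\md(\iota)-1)$ lies in $\bI^2$. Hence
\begin{equation}\label{c0b0}
c_0b_0=0,\qquad\text{and so}\qquad h\,\bar\cC\,b_0=0.
\end{equation}

\medskip\noindent\emph{Step 4: a Massey product.}
For $j=1,2$ put
\[
z_j=h^2\,\delta\cup[\epsilon_j]-c\cup(b_1w_{1j}+b_2w_{2j}).
\]
By \eqref{ddelta}, \eqref{Bgen} and \eqref{c0b0} we have $h^2\partial\delta=-h\,c\cup\beta$. So $z_j$ is a $2$-cocycle with values in $D(1)$, and its local invariants add up to zero. They vanish outside $Np$. At $v\mid p$, \eqref{atp} shows that $z_j$ is cohomologous to $h^2(\delta+yb)\cup[\epsilon_j]$. This is the cup product of an unramified character with a unit, so it is trivial. Consequently the invariant of $z_j$ at $\fN$ vanishes.

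We now compute that invariant. The norm $\F_{N^3}^\times\to\F_N^\times$ is an isomorphism on $p$-parts, and $\epsilon_j$ has norm $\pm1$. So $[\epsilon_j]=\partial\theta_j$ on $G_{F_\fN}$, for some $\theta_j\in\Z_p(1)$. Adding the coboundary of $h^2\delta\cup\theta_j$, we see that $z_j$ is locally cohomologous to
\[
-c\cup(b_1w'_{1j}+b_2w'_{2j}),\qquad\text{where }w'_{ij}=w_{ij}+h\,[\epsilon_i]\cup\theta_j.
\]
The $w'_{ij}$ are unramified cocycles. Up to sign, the invariant is therefore obtained by evaluating $c$ on $\iota$ and $w'_{ij}$ on the Frobenius $\sigma_N^3$:
\[
w'_{1j}(\sigma_N^3)\,c_0b_1+w'_{2j}(\sigma_N^3)\,c_0b_2=0\qquad(j=1,2).
\]
Since $[\epsilon_i](\sigma_N^3)=(N^3-1)\theta_i$ tends to zero, the matrix $w'(\sigma_N^3)$ tends to $w(\tau^3)$. By \eqref{heis}, $c_0b_1$ and $c_0b_2$ have bounded order. With \eqref{Cgen}, \eqref{Bgen} and \eqref{c0b0}, this shows that $D_0$ has bounded exponent. So $D_0$ has bounded order.

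\medskip\noindent\emph{Step 5: conclusion.}
Modulo $D_0$, the cochain $\delta$ is a homomorphism. By \eqref{atp} it is unramified outside $\fN$. It is also surjective: the ideal $\bI$ is generated by the values of $\ma+\md-\nu-1$, and $\ma\md-\mb\mc=\nu$ gives $\ma-\nu=-\nu\delta$ in $D/D_0$. So $D/D_0$ is a quotient of the $p$-part of the ray class group of $F$ modulo $\fN$. Since $p^t\,\|\,N^3-1$, its order is at most $p^t$ times the class number of $F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:phi}}
Take the sequence and the integer $e$ of Proposition \ref{tangent}, with $t>e$. Base change defines a homomorphism $\bT\to\TT$. Since $H$ is unramified at $N$ and $p$, the prime $\ell$ defining $\varpi$ can be taken to split completely in $F$. Then $\varpi$ lifts to an element $\tilde\varpi\in\bI$, and the maps $\bT\to\TT$ and $\bI\to I$ are onto.

Let $\fa=\ker(\bI\to I)$. We have $\bI^2=\tilde\varpi\bI+\fa\bI$. As $\varpi$ is not a zero divisor in $\TT$, it follows that $\fa\cap\bI^2=\fa\bI$. Hence
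\[
\#(\fa/\fa\bI)=\#(\bI/\bI^2)/\#(I/I^2)\le p^e.
\]
The Fitting ideal of the $\bT$-module $\fa$ therefore contains an element $T\equiv p^e\pmod\bI$. It kills $\fa$, so it vanishes on each cuspidal eigensystem of $\bT$ that does not factor through $\TT$.

Let $\HH'$ be the projection of $T_pJ_F$ to the eigenspaces that do factor through $\TT$. Then $\HH'[1/p]\simeq\HH[1/p]$ as $\TT[G_F]$-modules. By the previous paragraph, $p^e\kappa_F=\kappa_F\circ T$ factors through a map
\[
\kappa':\HH'\longrightarrow\TT/I,
\]
which is $\TT$-linear and $G_F$-invariant. By Lemma \ref{vanish}, its image is $p^e\Z/p^t\Z$.

Choose $v\in\HH'^+$ with $\kappa'(v)=p^e$. After a small perturbation, $v$ generates $\HH'^+[1/p]$ over $\TT[1/p]$. By \eqref{index}, the module $\HH'^+/\TT v$ has order at most $p^e$ modulo $I$. So its Fitting ideal contains an element $T'\equiv p^e\pmod I$, and $T'\HH'^+\subset\TT v$. Normalise the isomorphism $\HH'[1/p]\simeq\HH[1/p]$ so that $v$ becomes a generator of $\HH^+$ with $\kappa^+(v)=1$. Put
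\[
\varphi_0=p^eT':\HH'\longrightarrow\HH[1/p].
\]

For $y\in\HH'^+$, write $T'y=sv$ with $s\in\TT$. Then $\varphi_0y\in\HH^+$, and
\[
\kappa^+(\varphi_0y)=p^es=\kappa'(sv)=p^e\kappa'(y)\quad\text{in }\TT/I.
\]
For $y\in\HH'^-$, invariance gives $\kappa'((\iota y)^+)=\kappa'(y)=0$. So $(\iota\varphi_0y)^+=\varphi_0((\iota y)^+)$ lies in $\HH^+\cap\ker\kappa^+=I\HH^+$. By Lemma \ref{saturate}, $\varphi_0y\in\HH^-$.

Thus $\varphi_0$ defines a $G_F$-homomorphism $T_pJ_F\to T_pJ$ with $\kappa^+\circ\varphi_0=p^{2e}\kappa_F$. By the theorem of Faltings \cite{Fa}, it lies in $\Hom_F(J_F,J)\otimes\Z_p$. Any $\varphi\in\Hom_F(J_F,J)$ congruent to it modulo $p^t$ has the required property. \qed

\section{Proof of the main theorems}\label{sec:pf}

Fix $\fp$ and an $L$-embedding $\bar\Q\to\bar L_\fp$. For quantities defined modulo $p^t$ along a test sequence, we write $a_N\sim b_N$ if the difference of their lifts tends to zero. This makes sense even when fixed constants with denominators appear. Proposition \ref{prop:rec} gives $s_N\sim c_\fp r_N$, and $r_N$ has bounded valuation. So $c_\fp$ can be read off from any test sequence. Below, a \emph{constant} is an algebraic number independent of $N$, of $\fp$ and of the embedding.

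\subsection{Proof of Theorem \ref{thmA}}
Take $M$ and $\epsilon$ from Theorem \ref{thm:rm}. Let $E$ be the narrow ray class field of $K$ modulo $M$. Let $\sigma$ be the Artin symbol of the ideals $(\pi)$ with $\pi\equiv1\pmod M$ and $\pi>0>\pi'$. In the induced basis, $\rho(\sigma)=\pm\smat100{-1}$. This matrix spans the line of $\Ad$ on which $G_\Q$ acts by the character of $K$, so $u(\rho(\sigma)^0)$ is a nonzero multiple of $\epsilon$.

The primes of a test sequence have the form \eqref{Npi}, and $r_N\sim C\log(\epsilon\bmod\pi)$ for a constant $C\ne0$. On the other hand, Theorem \ref{thm:rm}, \eqref{dhrv} and \eqref{kappaRM} give
\[
s_N\sim\pm\frac1{12}\sum_jC_j\bigl(\Psi(\beta_j(\epsilon))-\Psi(\alpha_j(\epsilon))\bigr)\cdot\log(\epsilon\bmod\pi),
\]
with the fixed sign of \eqref{dhrv}. Hence $c_\fp$ equals a constant $c$. As this holds for every embedding, $c$ lies in $L$. Moreover $c\ne0$, and $mc$ is integral at every $\fp$, so $mc\in R$. Proposition \ref{prop:rec} now gives the theorem, with $u_g=mc\cdot u$. \qed

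\subsection{Proof of Theorem \ref{thmB}}
Use the test sequence and the homomorphisms $\varphi$ of Theorem \ref{thm:phi}. We first reduce \eqref{main} modulo the Eisenstein ideal. Write $\Theta_\psi=\Theta(\varphi\gamma_K,\gamma_\psi)$, and let $\bar G$ be the form whose coefficients are conjugate to those of $G$. Then $|G_f|^2=G_f\bar G_f$ and $|\Theta_{\psi,f}|^2=\Theta_{\psi,f}\Theta_{\bar\psi,f}$.

Choose generators of the free $\TT$-modules $S_2(N)_{\mathfrak m}$ and $\YY_{\mathfrak m}$. Let $t_1,t_1',t_2,t_2',t_3,t_4\in\TT\otimes\bar\Z_p$ be the coordinates of $G,\bar G,\Theta_\psi,\Theta_{\bar\psi},\varphi x_F,x$. Since $\TT$ is reduced, Theorem \ref{thm:ex} says that
\[
t_1t_1'\,t_3^2=Q\,t_2t_2'\,t_4^2.
\]
Both $\fS$ and $\deg$ are $\TT$-linear maps to $\TT/I$, and $\deg x=1$. Clear the fixed denominator of $Q$ and reduce modulo $I$. Writing $Q_{\rm Eis}$ for the value of $Q$ at $T_\ell=\ell+1$, we get
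\[
\langle G,\fS\rangle\,\langle\bar G,\fS\rangle\,\deg(\varphi x_F)^2\sim Q_{\rm Eis}\,\langle\Theta_\psi,\fS\rangle\,\langle\Theta_{\bar\psi},\fS\rangle.
\]
By \eqref{AL} we have $\langle\bar G,\fS\rangle=-\chi(N)^{-1}s_N$, where $\chi(N)=\det\rho(\sigma)$ is a constant. Theorem \ref{thm:phi}, together with Lemma \ref{vanish} and \eqref{dhrv}, gives
\[
\deg(\varphi x_F)=\pm p^{2e}\deg x_F,\qquad\langle\Theta_\psi,\fS\rangle=\pm\frac{p^{2e}}{24}\,\kappa_F(\gamma_K)\,\kappa^-(\gamma_\psi).
\]
The second formula holds with the same sign for $\bar\psi$. Since $e$ is fixed, the factor $p^{4e}$ can be cancelled, and $\varphi$ disappears:
\begin{equation}\label{final}
s_N^2\sim-\frac{\chi(N)\,Q_{\rm Eis}}{(24\deg x_F)^2}\;\kappa^-(\gamma_\psi)\,\kappa^-(\gamma_{\bar\psi})\;\kappa_F(\gamma_K)^2.
\end{equation}

The terms $\kappa^-(\gamma_\psi)$ and $\kappa^-(\gamma_{\bar\psi})$ are reductions of constants. If $F$ is cyclic, this follows from the congruence
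\[
\kappa^-(\{0,a/n_\psi\})\equiv12\bigl(s(a,n_\psi)-s(Na,n_\psi)\bigr)\pmod{p^t},
\]
where $s(\cdot,\cdot)$ is the Dedekind sum. The congruence is a consequence of Dedekind's reciprocity law (cf.\ \cite[Ch.~II]{Maz2}), and the class of $N$ modulo $n_\psi$ is determined by $\sigma$. If $F$ is not cyclic, take $\mathfrak n$ below $\cN$. Then $\kappa^-(\gamma_\fa)$ is the difference of the values of $\Psi$ on the fundamental totally positive unit acting on $\fa\mathfrak n$ and on $\fa$. It depends only on the narrow classes of $\fa$ and $\mathfrak n$, and the latter is again determined by $\sigma$.

It remains to identify $\kappa_F(\gamma_K)$. The cycle $\gamma_K$ consists of $h_K$ circles. Each is closed up by the same element $a\in K^\times/F^\times$, which lies in $\hat F^\times\hat\cO_K^\times$. Neither $h_K$ nor $a$ depends on $N$. The quotient $\epsilon_K$ of $a$ by its conjugate over $F$ is a unit of infinite order and relative norm one. The definition of $\kappa_F$ gives
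\[
\kappa_F(\gamma_K)=\pm\frac{h_K}2\log\Nm_{\F_{N^3}/\F_N}(\epsilon_K\bmod\cN)=\pm\frac{h_K}2\log\bigl(\epsilon_K^{1+\sigma+\sigma^2}\bmod\cN\bigr).
\]
Let $v\in\Ad\otimes L$ span the line on which $G_F$ acts by $\eta_K$. Then $u(v)$ is a nonzero multiple of $\epsilon_K$. The vectors $\rho(\sigma)^0$ and $v+\sigma v+\sigma^2v$ both span the line fixed by $\sigma$. So $u(\rho(\sigma)^0)$ is a nonzero multiple of $\epsilon_K^{1+\sigma+\sigma^2}$, and $\kappa_F(\gamma_K)^2\sim C\,r_N^2$ for a constant $C$.

By \eqref{final}, $c_\fp^2$ therefore equals a constant $c_0$. As before, $c_0\in L^\times$. It is a square in $L_\fp$ for every prime $\fp$ of $R$, so by the Chebotarev theorem $c_0=c^2$ with $c\in L^\times$. Thus $c_\fp=\varepsilon_\fp c$ with $\varepsilon_\fp=\pm1$, and $mc\in R$. Proposition \ref{prop:rec} now gives the theorem for all $N$, with $u_g=mc\cdot u$. \qed

\begin{thebibliography}{DHRV}

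\bibitem[CST]{CST} L.~Cai, J.~Shu, Y.~Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory \textbf{8} (2014).

\bibitem[CE]{CE} F.~Calegari, M.~Emerton, \emph{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. \textbf{160} (2005).

\bibitem[CG]{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018).

\bibitem[CS]{CS} F.~Calegari, J.~Specter, \emph{Pseudorepresentations of weight one are unramified}, Algebra Number Theory \textbf{13} (2019).

\bibitem[Ca1]{Ca1} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986).

\bibitem[Ca2]{Ca2} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem[Co]{Co} D.~Collins, \emph{Anticyclotomic $p$-adic $L$-functions and Ichino's formula}, Ann. Math. Qu\'ebec \textbf{44} (2020); arXiv:1612.06948.

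\bibitem[DHRV]{DHRV} H.~Darmon, M.~Harris, V.~Rotger, A.~Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. \textbf{72} (2022), 145--207; arXiv:2207.01304.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. \textbf{288}, Springer, 1972.

\bibitem[HV]{HV} M.~Harris, A.~Venkatesh, \emph{Derived Hecke algebra for weight one forms}, Exp. Math. \textbf{28} (2019), 342--361.

\bibitem[Ho]{Ho} R.~Howe, \emph{$\theta$-series and invariant theory}, Proc. Sympos. Pure Math. \textbf{33}, Part 1, Amer. Math. Soc., 1979.

\bibitem[Ich]{Ich} A.~Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. \textbf{145} (2008).

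\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro, J.~Shalika, \emph{Rel\`evement cubique non normal}, C. R. Acad. Sci. Paris \textbf{292} (1981).

\bibitem[Ja]{Ja} F.~Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. \textbf{116} (1999).

\bibitem[La]{La} R.~Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Studies \textbf{96}, Princeton, 1980.

\bibitem[Lec]{Lec} E.~Lecouturier, \emph{On triple product $L$-functions and a conjecture of Harris--Venkatesh}, arXiv:2206.05560.

\bibitem[Mar]{Mar} D.~Marcil, \emph{Numerical verification of a conjecture of Harris and Venkatesh}, J. Number Theory \textbf{221} (2021).

\bibitem[Maz1]{Maz} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977).

\bibitem[Maz2]{Maz2} B.~Mazur, \emph{On the arithmetic of special values of $L$ functions}, Invent. Math. \textbf{55} (1979).

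\bibitem[MV]{MV} P.~Michel, A.~Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem[MS]{MS} J.~Milne, K.-y.~Shih, \emph{The action of complex conjugation on a Shimura variety}, Ann. of Math. \textbf{113} (1981).

\bibitem[Raj]{Raj} A.~Rajaei, \emph{On the levels of mod $\ell$ Hilbert modular forms}, J. Reine Angew. Math. \textbf{537} (2001).

\bibitem[Ray]{Ray} M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102} (1974).

\bibitem[Ri]{Ri} K.~Ribet, \emph{Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. \textbf{101} (1975).

\bibitem[RT]{RT} K.~Ribet, S.~Takahashi, \emph{Parametrizations of elliptic curves by Shimura curves and by classical modular curves}, Proc. Nat. Acad. Sci. USA \textbf{94} (1997).

\bibitem[So]{So} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. \textbf{55} (1979).

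\bibitem[V]{V} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi \textbf{7} (2019), e7.

\bibitem[WWE]{WWE} P.~Wake, C.~Wang-Erickson, \emph{The rank of Mazur's Eisenstein ideal}, Duke Math. J. \textbf{169} (2020).

\bibitem[Zh]{Zh} R.~Zhang, \emph{The Harris--Venkatesh conjecture for derived Hecke operators I: imaginary dihedral forms}, arXiv:2301.00570.

\end{thebibliography}

\end{document}
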